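\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\KP}{\mathbb{KP}}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\centerline{\bf\Large The Limits of the $\frac\pi2$-Theorems}

\vskip6mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} We show that the Grove--Shiohama diameter sphere theorem fails when $\sec\geq1$ is relaxed to $\Ric_2\geq2$. Every projective space of dimension at least $3$, including the Cayley plane, has a metric with $\Ric_2>2$ and diameter at least $\frac\pi2+c$, where $c>0$ is universal. Under $\Ric_k\geq k$, the real, complex and quaternionic projective spaces reach diameter $\pi-C/\sqrt k$ in every dimension larger than $k$. We also disprove the conjecture of Su, Sun and Wang that their isometrical $\mathbb{CP}^n$-theorem extends to Alexandrov spaces.

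\setcounter{section}{-1}

\section{Introduction}

Let $M^n$ be a closed Riemannian manifold with $\sec\geq1$. If $\diam(M)>\frac\pi2$, then $M$ is homeomorphic to a sphere (Grove--Shiohama, [GS]). If $\diam(M)=\frac\pi2$ and $M$ is simply connected, then $M$ is a topological sphere or is isometric to a projective space $\KP^m$ (Gromoll--Grove and Wilking, [GG], [Wi]). Here $\mathbb K=\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$ and $m\geq2$, with $m=2$ for $\mathbb O$. The canonical metric of $\KP^m$ has minimal curvature $1$ and diameter $\frac\pi2$. Su, Sun and Wang [SSW] obtained a purely isometric theorem of this kind, for manifolds containing two totally geodesic submanifolds at distance $\frac\pi2$. All of these results rest on Toponogov's theorem, and one is led to ask:
\begin{equation}\label{Q}
\text{\it Do the $\tfrac\pi2$-theorems hold beyond Riemannian manifolds with $\sec\geq1$?}
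\end{equation}
One may weaken either the curvature bound or the smoothness. We consider both.

The standard weakenings of the curvature bound are the intermediate Ricci bounds ([Wu]). One writes $\Ric_k\geq k$ if
$$\sec(v,w_1)+\dots+\sec(v,w_k)\geq k\quad\text{for all orthonormal }v,w_1,\dots,w_k .$$
The case $k=1$ is $\sec\geq1$, the case $k=n-1$ is $\Ric\geq n-1$, and the condition becomes weaker as $k$ grows.

For $k=n-1$ there is no diameter sphere theorem: Anderson [An] and Otsu [Ot] constructed non-spheres with diameter close to $\pi$. Flexible constructions are also known for $k$ above the middle dimension; see Reiser--Wraith [ReW] and Reiser--Zarei [ReZ]. For small $k$, on the other hand, much of the theory of $\sec\geq1$ persists, including rigidity at $\frac\pi2$. Guijarro and Wilhelm [GW] proved that if $\Ric_k\geq k$ and some closed embedded submanifold of dimension at least $k$ has focal radius $\frac\pi2$, then $M$ is covered by a standard sphere or projective space. One might therefore expect the diameter theorems to hold for $\Ric_2\geq2$, at least in high dimensions. They do not.

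\vskip2mm

\noindent{\bf Main Theorem.} {\it
{\rm(a)} For every $\theta\in(0,1]$ there is $c>0$ such that every projective space $\KP^m$ of dimension $n\geq3$ has a metric with $\diam\geq\frac\pi2+c$ and
\begin{equation}\label{theta}
\sec(v,w_1)+\theta\sec(v,w_2)>1+\theta\quad\text{for all orthonormal }v,w_1,w_2 .
\end{equation}
For $\theta=1$ this says that $\Ric_2>2$.

{\rm(b)} There is a universal constant $C$ such that, for every $k$, each real, complex or quaternionic projective space of dimension $n>k$ has a metric with
$$\Ric_k\geq k\quad\text{and}\quad\diam\geq\pi-\frac{C}{\sqrt k}.$$}

\noindent{\bf Remark 0.1.} (0.1.1) By (a), the Grove--Shiohama theorem is false under $\Ric_k\geq k$ for every $2\leq k\leq n-1$. It is false for simply connected manifolds in every even dimension $n\geq4$. Shrinking the metrics to diameter $\frac\pi2$ shows that the Gromoll--Grove theorem is false as well.

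(0.1.2) Inequality (\ref{theta}) with $\theta=0$ is $\sec>1$. So the diameter sphere theorem is lost as soon as the second smallest eigenvalue of the Jacobi operator is given any positive weight. If $c$ is allowed to shrink, the metrics in (a) can be taken arbitrarily $C^\infty$-close to the canonical one.

(0.1.3) In (b), the $k$ needed to reach diameter $\pi-\varepsilon$ depends only on $\varepsilon$. Thus the phenomenon found by Anderson and Otsu occurs even when $k/n$ is arbitrarily small.

\vskip2mm

We turn to smoothness. Let $X$ be a compact $n$-dimensional Alexandrov space with curvature $\geq1$. Let $X_1,X_2$ be compact convex subsets without boundary, of dimensions $n_1,n_2$, at distance at least $\frac\pi2$. Rong and Wang [RW] proved that $n_1+n_2\leq n-1$, and that in the case of equality $X$ is isometric to a finite quotient of a spherical join. The next case is the following conjecture, whose Riemannian version is the main result of [SSW].

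\vskip2mm

\noindent{\bf Conjecture 0.2 ([SSW, Conjecture 0.3]).} {\it If $n_1+n_2=n-2$, then either $X_1\cup X_2$ lies in a compact convex subset of dimension $n-1$, or $X$ is isometric to the quotient of a spherical join by a $1$-dimensional Lie group.}

\vskip2mm

As in [RW] and in the examples of [SSW], the group is understood to act isometrically on each factor and diagonally on the join.

\vskip2mm

\noindent{\bf Theorem 0.3.} {\it Conjecture 0.2 is false. For all $a,b\geq1$ there is an Alexandrov space $X$ with curvature $\geq1$, homeomorphic to $\mathbb{CP}^{a+b+1}$, with the following properties. It contains convex subsets $X_1\cong\mathbb{CP}^a$ and $X_2\cong\mathbb{CP}^b$ at distance $\frac\pi2$. No compact convex subset of positive codimension contains $X_1\cup X_2$. And $X$ is not isometric to the quotient of a spherical join by any compact group.}

\vskip2mm

Our results are all constructions. We prove no upper bound for the diameter, and we leave the following open.

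\vskip2mm

\noindent{\bf Problem 0.4.} {\it For projective spaces of dimension much larger than $k$, is $k^{-1/2}$ the optimal order in part {\rm(b)}?}

\vskip2mm

\noindent{\bf Remark 0.5.} {\it The key points of the proofs.}

(0.5.1) For (a) we stretch all minimal geodesics between two points at distance $\frac\pi2$. To first order only the planes of curvature $1$ matter. These are tangent to totally geodesic real projective planes, so the computation is two-dimensional, even for the Cayley plane. Testing a variation on totally geodesic surfaces is a classical device (cf.\ [St]). The new ingredient is a family of variations that raise the curvature as much as we like on all but a thin set of these planes, at almost no cost in length. On the thin set we face an ordinary differential inequality, which we can solve whenever $\theta>0$.

(0.5.2) For (b) we use a doubly warped product, as in [An] and [Ot]. The point is to confine all low curvature to a factor of dimension at most $8$.

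(0.5.3) The space in Theorem 0.3 is a Cheeger deformation ([Ch]) of a quotient of a join. In general such a deformation does not preserve the lower bound $1$, but here it does.

\section{Variations of Curvature and Distance}

We write $|pq|$ for distance. For a symmetric $2$-tensor $h$ on $(M,g)$ and a tangent plane $\sigma$, put
$$K'_h(\sigma)=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\sec_{g+\varepsilon h}(\sigma).$$
This is linear in $h$ and continuous in $\sigma$, and $K'_{-g}=\sec_g$.

\begin{lemma}\label{gauss}
If $\sigma$ is tangent to a totally geodesic surface $N$, then $K'_h(\sigma)$ is the derivative of the Gauss curvature of $(g+\varepsilon h)|_N$.
\end{lemma}

\noindent{\bf Proof.} The second fundamental form of $N$ for $g+\varepsilon h$ is $O(\varepsilon)$, and it enters the Gauss equation quadratically. \hfill$\Box$

\begin{lemma}\label{crit}
Let $(M,g)$ be closed with $\sec\geq1$, let $|pq|=\frac\pi2$, and let $\theta>0$. Suppose that

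{\rm(i)} $K'_h(\sigma_1)+\theta K'_h(\sigma_2)>0$ whenever $v,w_1,w_2$ are orthonormal and both planes $\sigma_j=v\wedge w_j$ have curvature $1$;

{\rm(ii)} $\int_\gamma h(\gamma',\gamma')>0$ for every unit speed minimal geodesic $\gamma$ from $p$ to $q$.

\noindent Then, for all small $\varepsilon>0$, the metric $g_\varepsilon=g+\varepsilon h$ satisfies {\rm(\ref{theta})} and $|pq|_{g_\varepsilon}>\frac\pi2$.
\end{lemma}

\noindent{\bf Proof.} Uniformly in $\sigma$,
$$\sec_{g_\varepsilon}(\sigma)=\sec_g(\sigma)+\varepsilon K'_h(\sigma)+O(\varepsilon^2).$$
Suppose that (\ref{theta}) fails along a sequence $\varepsilon\to0^+$. A subsequence of the offending triples converges to a $g$-orthonormal triple. Since $\sec_g\geq1$, both limit planes have curvature $1$, and $K'_h(\sigma_1)+\theta K'_h(\sigma_2)\leq0$. This contradicts (i).

Along any sequence $\varepsilon\to0^+$, minimal $g_\varepsilon$-geodesics from $p$ to $q$ subconverge in $C^1$ to a minimal $g$-geodesic $\gamma$. Their $g$-lengths are at least $\frac\pi2$. So their $g_\varepsilon$-lengths are at least $\frac\pi2+\frac\varepsilon2\int_\gamma h(\gamma',\gamma')+o(\varepsilon)$, and (ii) applies. \hfill$\Box$

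\vskip2mm

We will use the curvature of a doubly warped product
$$dt^2+a(t)^2g_1+b(t)^2g_2,$$
where $g_1,g_2$ are unit sphere metrics. Let $E_0=\mathbb R\partial_t$, and let $E_1,E_2$ be the tangent spaces of the spheres. The curvature operator acts on $E_i\wedge E_j$ as the scalar $k_{ij}$, where
\begin{equation}\label{warp}
k_{01}=-\frac{a''}a,\quad k_{02}=-\frac{b''}b,\quad k_{12}=-\frac{a'b'}{ab},\quad
k_{11}=\frac{1-a'^2}{a^2},\quad k_{22}=\frac{1-b'^2}{b^2}.
\end{equation}
Thus a unit simple bivector $\sigma$ with components $\sigma_{ij}\in E_i\wedge E_j$ has $\sec(\sigma)=\sum k_{ij}|\sigma_{ij}|^2$.

\section{Preliminaries}

In this section $M=\KP^m$ carries its canonical metric $g$. We use the following standard facts ([Be, Chapter 3]).

A plane has curvature $1$ if and only if it is tangent to a totally geodesic $\mathbb{RP}^2$ of curvature $1$. We call both the plane and the surface {\it real}. The space $M$ is the set of Hermitian idempotents of trace one in the $(m+1)\times(m+1)$ matrices over $\mathbb K$. In this model the geodesics are round circles of period $\pi$, and $\cos^2|xy|$ is the trace pairing of $x$ and $y$.

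Let $p,q$ be the first two diagonal idempotents, and let $L\cong\KP^1$ be the projective line through them. Put
$$f_0=\cos^2|\cdot p|,\qquad f_1=\cos^2|\cdot q|,\qquad f=f_0+f_1=\cos^2|\cdot L| .$$
If $x,y\in L$ and $|xy|=\frac\pi2$, then $x+y=p+q$, so
\begin{equation}\label{pair}
f=\cos^2|\cdot x|+\cos^2|\cdot y| .
\end{equation}
Define $r,s\in[0,\frac\pi2]$ by
$$f=\sin^2r,\qquad f_0=f\cos^2s ,$$
where $s$ is defined only when $r>0$. Thus $L=\{r=\frac\pi2\}$. Each of $f_0,f_1,f$ satisfies $|\nabla u|^2=4u(1-u)$. Hence $df_0$ and $df_1$ have the same Gram matrix as the differentials of two squared coordinate functions on the unit $2$-sphere. It follows that, where $0<r,s<\frac\pi2$,
\begin{equation}\label{grad}
|\nabla r|=1,\qquad |\nabla s|=\frac1{\sin r}.
\end{equation}
On $\{r>0\}$ we define the smooth tensor
$$T=\frac12\Hess f+f\,g-\frac{df^2}{4f}.$$

Let $R$ be a real surface, covered by the unit sphere $\mathbb S^2\subset\mathbb R^3$. On each great circle, the lift of $\cos^2|\cdot x|$ has the form $A+B\cos2t+C\sin2t$. By the parallelogram law it is therefore the restriction of a quadratic form on $\mathbb R^3$. In particular, on $R$,
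\begin{equation}\label{quad}
f(z)=\langle Qz,z\rangle,\qquad T(v,v)=\langle Qv,v\rangle-\frac{\langle Qz,v\rangle^2}{\langle Qz,z\rangle},
\end{equation}
for a symmetric matrix $Q$ with $0\leq Q\leq I$. For a plane $\sigma$ tangent to $R$, let
$$\varrho(\sigma)=\text{the middle eigenvalue of }I-Q .$$
This is a continuous nonnegative function on the compact set of real planes. We write $|dr|_\sigma$ for the norm of the restriction of $dr$ to $\sigma$.

\begin{lemma}\label{radial}
Let $\sigma$ be a real plane at a point with $0<r<\frac\pi2$. There are numbers $m_{01},m_{02},m_{11},m_{12},m_{22}\geq0$ with sum $1$ such that, for every smooth function $y(r)$,
$$K'_{2yT}(\sigma)=-\frac{(y'\sin^2r)'}{\sin^2r}\,m_{01}-\Big(\frac{2y}{\sin^2r}+2y'\cot r\Big)m_{11}+y'\tan r\;m_{12}.$$
Moreover, $\nu=m_{02}+m_{12}+m_{22}$ satisfies $\nu\geq\varrho(\sigma)$ and $m_{01}\geq|dr|_\sigma^2-\nu$.
\end{lemma}

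\noindent{\bf Proof.} Let $R$ be the real surface tangent to $\sigma$, and let $Q$ be as in (\ref{quad}). The map
$$\iota(z)=\big(Q^{1/2}z,\,(I-Q)^{1/2}z\big)$$
embeds $\mathbb S^2$ as a great sphere in $\mathbb S^5\subset\mathbb R^3\oplus\mathbb R^3$. Write the metric of $\mathbb S^5$ as $dr^2+\sin^2r\,g_1+\cos^2r\,g_2$. By (\ref{quad}), $\iota$ preserves $r$ and pulls $\sin^2r\,g_1$ back to $T$.

Apply Lemma \ref{gauss} both in $M$ and in $\mathbb S^5$. It shows that $K'_{2yT}(\sigma)$ is the derivative of the curvature of the plane $\iota_*\sigma$ for the metric
$$dr^2+(1+\varepsilon y)^2\sin^2r\,g_1+\cos^2r\,g_2 .$$
All the numbers $k_{ij}$ in (\ref{warp}) equal $1$ at $\varepsilon=0$. Differentiating them gives the stated formula, with $m_{ij}=|(\iota_*\sigma)_{ij}|^2$. Also $m_{01}+m_{02}=|dr|^2_\sigma$, which gives the last inequality.

Let $t_1,t_2\in[0,1]$ be the eigenvalues of $\iota^*(\cos^2r\,g_2)$ on $\sigma$. Then $1-\nu=(1-t_1)(1-t_2)$, so $\nu\geq\max(t_1,t_2)$. With $P=I-Q$, the form $\iota^*(\cos^2r\,g_2)$ is the restriction to $z^\perp$ of
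$$v\mapsto\langle Pv,v\rangle-\frac{\langle Pz,v\rangle^2}{\langle Pz,z\rangle},$$
and the latter form has $z$ in its kernel. Hence $P$ differs from a matrix of rank one by a matrix of norm at most $\nu$. Therefore $\varrho(\sigma)\leq\nu$. \hfill$\Box$

\vskip2mm

Next let $\chi(s)$ be smooth with compact support in $(0,\frac\pi2)$. Let $\psi(r)$ be smooth, zero near $0$ and constant near $\frac\pi2$. Then
\begin{equation}\label{h0}
h_0=2\psi(r)\chi(s)\sin^2r\;ds^2
\end{equation}
is a smooth tensor on $M$. The function $\mu=(\psi'\sin^2r)'/\sin^2r$ has compact support in $(0,\frac\pi2)$.

\begin{lemma}\label{special}
Let $\sigma$ be a real plane with $\varrho(\sigma)=0$. If $r=0$ or $r=\frac\pi2$ at its base point, then $K'_{h_0}(\sigma)=0$. Otherwise $\sigma=\nabla r\wedge w$ for a unit vector $w\perp\nabla r$, and
$$K'_{h_0}(\sigma)=-\mu(r)\chi(s)\sin^2r\;ds(w)^2 .$$
\end{lemma}

\noindent{\bf Proof.} Since $I-Q$ has rank at most one, the real surface $R$ contains a closed geodesic lying in $L$. Let $o\in R$ be the pole of this geodesic. By (\ref{pair}), $f(o)=0$. So $Q$ has eigenvalues $1,1,0$, and $r|_R$ is the distance from $o$ in $R$. By (\ref{grad}), $\nabla r$ is tangent to $R$.

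Use polar coordinates $(r,\varphi)$ on $R$ about $o$. The quadratic form $f_0$ is nonnegative and vanishes at $o$. Hence $f_0/f$, and therefore $s$, depends only on $\varphi$. Thus
$$(g+\varepsilon h_0)|_R=dr^2+\sin^2r\,\big(1+2\varepsilon\,\psi(r)\chi(s)s_\varphi^2\big)\,d\varphi^2 .$$
The derivative of its Gauss curvature is $-\mu\chi s_\varphi^2$, and $s_\varphi=\pm\sin r\,ds(w)$. Now apply Lemma \ref{gauss}, using continuity at $r=0$ and $r=\frac\pi2$. \hfill$\Box$

\section{Proof of the Main Theorem}

\noindent{\bf Part a.} Diameter larger than $\frac\pi2$.

\vskip2mm

Fix $\theta\in(0,1]$ and $M=\KP^m$. We construct a tensor $h$ satisfying the hypotheses of Lemma \ref{crit}. That $c$ can be chosen independently of $m$ is shown in the Appendix.

\vskip2mm

{\it Step 1: the stretching.} Choose $\chi$ as above with $0\leq\chi\leq1$ and
$$\bar\chi:=\frac2\pi\int_0^{\pi/2}\chi\,ds>\frac1{1+\theta}.$$
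This is the only step that would be impossible for $\theta=0$. Let $G_1,G_2$ be smooth nondecreasing functions on $[0,\frac\pi2]$, equal to $0$ near $0$ and to $1$ near $\frac\pi2$. Put $I_j=\int_0^{\pi/2}G_j\sin^{-2}r\,dr$. Fix $G_1$, and take $G_2$ supported so close to $\frac\pi2$ that
\begin{equation}\label{delta}
\delta:=\bar\chi\,(I_1-I_2)-\frac{I_1}{1+\theta}>0 .
\end{equation}
Define
$$\psi(r)=\int_0^r\frac{G_1-G_2}{\sin^2u}\,du,\qquad \kappa(r)=\frac{G_1'(r)}{(1+\theta)\sin^2r},$$
and let $h_0$ be given by (\ref{h0}). Then $\kappa\geq0$ has compact support in $(0,\frac\pi2)$, and
\begin{equation}\label{mu}
\mu\leq(1+\theta)\kappa,\qquad\psi(\tfrac\pi2)=I_1-I_2 .
\end{equation}

\vskip1mm

{\it Step 2: the critical planes.} On real planes define the continuous function
$$F(\sigma)=\kappa(r)\,|dr|_\sigma^2+K'_{h_0}(\sigma).$$
Let $\mathcal T$ be the compact set of orthonormal triples $(v,w_1,w_2)$ for which both $\sigma_j=v\wedge w_j$ are real.

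\vskip1mm

\noindent{\bf Claim}: {\it If a triple in $\mathcal T$ has $\varrho(\sigma_1)=\varrho(\sigma_2)=0$, then $F(\sigma_1)+\theta F(\sigma_2)\geq0$.}

\vskip1mm

If $r=0$ or $r=\frac\pi2$, both terms vanish by Lemma \ref{special}. Otherwise both planes contain $\nabla r$. They meet in the line spanned by $v$, so $v=\pm\nabla r$. By Lemma \ref{special},
$$F(\sigma_1)+\theta F(\sigma_2)=(1+\theta)\kappa-\mu\,\chi\sin^2r\,\big(ds(w_1)^2+\theta\,ds(w_2)^2\big).$$
By (\ref{grad}) and Bessel's inequality, the factor multiplying $\mu$ lies in $[0,1]$. The claim now follows from (\ref{mu}).

\vskip1mm

By the claim and the compactness of $\mathcal T$, there is a constant $\Lambda\geq\max\kappa$ such that, on $\mathcal T$,
\begin{equation}\label{Lambda}
F(\sigma_1)+\theta F(\sigma_2)+(\Lambda-\max\kappa)\big(\varrho(\sigma_1)+\theta\varrho(\sigma_2)\big)\geq-\frac\delta2 .
\end{equation}
We have no control over the size of $\Lambda$. The next step shows that none is needed.

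\vskip2mm

{\it Step 3: a correction whose cost does not depend on $\Lambda$.} The function $y_0=\frac12(1-r\cot r)$ satisfies
\begin{equation}\label{y0}
y_0'=\frac1{\sin^2r}\int_0^r\sin^2u\,du,\qquad \frac{2y_0}{\sin^2r}+2y_0'\cot r=1,\qquad y_0(\tfrac\pi2)=\tfrac12 .
\end{equation}
Let $\zeta$ be smooth and nonincreasing on $[0,\frac\pi2]$, equal to $1$ near $0$ and to $0$ near $\frac\pi2$. Define $y$ by
$$y(0)=0,\qquad y'(r)=\frac{\zeta(r)}{\sin^2r}\int_0^r(\Lambda-\kappa)\sin^2u\,du .$$
If $\zeta$ were identically $1$, we would have $y(\frac\pi2)=\frac\Lambda2-\frac{I_1}{1+\theta}$. So we can choose $\zeta$ equal to $1$ on so large an interval that
\begin{equation}\label{yend}
y(\tfrac\pi2)\geq\frac\Lambda2-\frac{I_1}{1+\theta}-\frac\delta4 .
\end{equation}
Near $L$ the function $y$ is constant. Near $\{r=0\}$ it equals $\Lambda y_0$, which is $f$ times a smooth function of $f$. Hence $yT$ extends to a smooth tensor on $M$.

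Since $0\leq\kappa\leq\Lambda$, $0\leq\zeta\leq1$ and $\zeta'\leq0$, we have
$$0\leq y'\leq\Lambda y_0',\qquad y\leq\Lambda y_0,\qquad (y'\sin^2r)'\leq(\Lambda-\kappa)\sin^2r .$$
Insert these bounds in Lemma \ref{radial}, and add $K'_{-\Lambda g}(\sigma)=\Lambda\sum m_{ij}$. The coefficient of $m_{01}$ is then at least $\kappa$. That of $m_{11}$ is nonnegative by (\ref{y0}). The other three are at least $\Lambda$. Therefore
\begin{equation}\label{corr}
K'_{2yT-\Lambda g}(\sigma)\geq\kappa\,m_{01}+\Lambda\nu\geq\kappa\,|dr|^2_\sigma+(\Lambda-\kappa)\varrho(\sigma)
\end{equation}
for real planes with $0<r<\frac\pi2$. By continuity, the inequality between the outer terms holds for all real planes.

\vskip2mm

{\it Step 4: conclusion.} Let
\begin{equation}\label{h}
h=h_0+2yT-(\Lambda+\delta)g .
\end{equation}
By (\ref{Lambda}) and (\ref{corr}), on $\mathcal T$ we have
$$K'_h(\sigma_1)+\theta K'_h(\sigma_2)\geq-\frac\delta2+(1+\theta)\delta>0 .$$

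Let $\gamma$ be a minimal geodesic from $p$ to $q$. Along $\gamma$ we have $f\equiv1$, and $s$ is the arc length. Hence $T(\gamma',\gamma')=1$. By (\ref{delta}), (\ref{mu}) and (\ref{yend}),
$$\frac2\pi\int_\gamma h(\gamma',\gamma')=2\bar\chi(I_1-I_2)+2y(\tfrac\pi2)-\Lambda-\delta\geq\frac\delta2>0 .$$
So Lemma \ref{crit} applies, and $g+\varepsilon h$ is the required metric for all small $\varepsilon>0$. \hfill$\Box$

\vskip3mm

\noindent{\bf Part b.} Diameter close to $\pi$.

\vskip2mm

We may assume that $k$ exceeds any given universal constant. Indeed, for bounded $k$ the canonical metric works once $C$ is large.

Let $d=\dim_{\mathbb R}\mathbb K\in\{1,2,4\}$ and $N=n-d-1$. We construct a metric
$$\hat g=dt^2+a(t)^2g_{\mathbb S^{2d-1}}+b(t)^2g_{\mathbb S^N},\qquad 0\leq t\leq\ell,$$
on the unit sphere of $\mathbb K^2\oplus\mathbb K^{m-1}$. The unit scalars act on it freely and isometrically, with quotient $\KP^m$.

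\vskip2mm

{\it Step 1: the functions.} Fix two smooth functions on $[0,\infty)$. The first, $\zeta$, is nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The second, $\Gamma_0$, is nondecreasing, equal to $0$ near $0$ and to $\log4$ on $[1,\infty)$. For $0<\rho\leq\frac14$ put
$$\eta(t)=\frac{\zeta(t)\rho^2}{t^2+\rho^2},\qquad\phi(t)=t+\int_0^t\eta,\qquad\Gamma(t)=\Gamma_0(t/\rho).$$
Define $\ell$ by $\phi(\ell)=\frac\pi2$. Since $\int_0^\infty\eta\leq\frac\pi2\rho$, we have $\ell\geq\frac\pi2(1-\rho)>1$. Let
$$a=\tfrac12e^{\Gamma}\sin\phi,$$
and let $b$ be the solution of $b'=-b\tan\phi$ that equals $\cos\phi$ on $[1,\ell]$.

At $t=0$, the function $a$ is odd with $a'(0)=1$, and $b$ is even and positive. Near $t=\ell$, we have $a=2\cos(\ell-t)$ and $b=\sin(\ell-t)$. So $\hat g$ is a smooth metric on the sphere, whose usual join coordinate is $\phi$.

\vskip2mm

{\it Step 2: the curvature.} By (\ref{warp}),
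$$k_{02}=1+\frac{\eta}{\cos^2\phi}\geq1+\eta,\qquad k_{12}=\phi'+\Gamma'\tan\phi\geq1+\eta .$$
The function $b'^2+b^2$ has derivative $2b'(b''+b)\geq0$ and equals $1$ near $\ell$. Hence $k_{22}\geq1$. Next,
$$k_{01}=\phi'^2-\phi''\cot\phi-\Gamma''-\Gamma'^2-2\Gamma'\phi'\cot\phi .$$
Here $1\leq\phi'\leq2$, $\phi''\leq0$ and $0\leq\cot\phi\leq1/t$.

For $t\geq\rho$ the function $\Gamma$ is constant. So $k_{01}\geq1$ and $k_{11}\geq-(\phi'\cot\phi)^2\geq-4/t^2$.

For $t\leq\rho$ we get $k_{01}\geq-A/\rho^2$, where
$$A=\max_{0<x\leq1}\big(|\Gamma_0''(x)|+\Gamma_0'(x)^2+4\Gamma_0'(x)/x\big).$$
Since $a'\geq0$, this gives $(a'^2)'\leq A\rho^{-2}(a^2)'$. Integrating from $0$ yields $k_{11}\geq-A/\rho^2$.

Now $\eta\geq\frac12$ on $[0,\rho]$, and $\eta\geq\rho^2/(2t^2)$ on $[\rho,\frac12]$. With $B=\max(2A,8)$, we conclude that everywhere
\begin{equation}\label{low}
k_{01},\,k_{11}\geq1-\lambda,\qquad\text{where }\lambda=17+B\eta/\rho^2 .
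\end{equation}

\vskip1mm

{\it Step 3: the bound on $\Ric_k$.} For $0<t<\ell$, write a tangent vector as $x=x^W+x^S$, with $x^W\in W=E_0\oplus E_1$ and $x^S\in E_2$. Note that $\dim W\leq8$. For orthonormal $v,w$, Step 2 gives
$$\sec(v,w)\geq1-\lambda\,|v^W\wedge w^W|^2+\eta\,|v^W\wedge w^S+v^S\wedge w^W|^2 .$$
Since $\langle v^S,w^S\rangle=-\langle v^W,w^W\rangle$, the last squared norm equals
$$|v^W|^2|w^S|^2+|v^S|^2|w^W|^2+2\langle v^W,w^W\rangle^2\ \geq\ |v^W|^2|w^S|^2 .$$
For orthonormal $v,w_1,\dots,w_k$, Bessel's inequality gives
$$\sum_j|v^W\wedge w_j^W|^2\leq7|v^W|^2,\qquad\sum_j|w_j^S|^2\geq k-8 .$$
Choose $\rho^2=7B/(k-8)$, which is at most $\frac1{16}$ for large $k$. By (\ref{low}),
$$\sum_j\sec(v,w_j)\geq k+|v^W|^2\big((k-8)\eta-7\lambda\big)\geq k-119 .$$
By continuity this holds on the whole sphere. By O'Neill's formula [ON], the quotient metric on $\KP^m$ also has $\Ric_k\geq k-119$.

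\vskip2mm

{\it Step 4: the diameter.} On $\mathbb S^{2d-1}\subset\mathbb K^2$ consider $u(z_0,z_1)=2\arccos|z_0|$. This function is $2$-Lipschitz and invariant under unit scalars. The points $p=[1:0:\dots:0]$ and $q=[0:1:0:\dots:0]$ have $(t,u)=(\ell,0)$ and $(\ell,\pi)$.

A curve from $p$ to $q$ that meets $\{t\leq\rho\}$ has length at least $2(\ell-\rho)$. On $\{t\geq\rho\}$ we have $a\geq2\sin t$. So there the map $(t,u)$ is $1$-Lipschitz into the unit sphere $dt^2+\sin^2t\,du^2$, in which the images of $p$ and $q$ are at distance $2\ell$. In either case,
$$|pq|\geq2(\ell-\rho)\geq\pi-(\pi+2)\rho .$$
Finally, multiply the metric by $1-119/k$. Then $\Ric_k\geq k$, and
$$\diam\geq\Big(1-\frac{119}k\Big)\big(\pi-(\pi+2)\rho\big)\geq\pi-\frac C{\sqrt k}$$
for a universal $C$. \hfill$\Box$

\section{Proof of Theorem 0.3}

Let $\Sigma_1$ and $\Sigma_2$ be round spheres of radius $\frac12$ and dimensions $2a+1$ and $2b+1$. Let $\xi_i$ generate the Hopf action on $\Sigma_i$ with period $2\pi$, and let $\beta_i$ be the connection form with $\beta_i(\xi_i)=1$. Then $X_i=\Sigma_i/S^1$ is a complex projective space of diameter $\frac\pi4$.

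The spherical join $Y=\Sigma_1*\Sigma_2$ has curvature $\geq1$ ([BGP]). So does its quotient $X_0$ by the circle action generated by $\xi=\xi_1+\xi_2$. The space $X_0$ is homeomorphic to $\mathbb{CP}^{a+b+1}$, and it contains $X_1$ and $X_2$ as convex subsets. On $U=X_0\setminus(X_1\cup X_2)$ its metric is
\begin{equation}\label{join}
dt^2+\cos^2t\,g_{X_1}+\sin^2t\,g_{X_2}+\phi^2\beta^2,\qquad 0<t<\tfrac\pi2,
\end{equation}
where $\beta=\beta_1-\beta_2$ and $\phi=\frac12\sin t\cos t$.

The field $\xi_1$ induces an isometric circle action on $X_0$ that fixes $X_1\cup X_2$. On $U$ its generator is $Z=\phi e$, where $e$ is a unit vector field. Let
$$X=(X_0\times\mathbb S^1)/S^1$$
be the Cheeger deformation along this action, with $\mathbb S^1$ of length $2\pi$. This is an Alexandrov space with curvature $\geq0$, which we identify with $X_0$ as a topological space. On $U$ its metric is (\ref{join}) with $\phi$ replaced by $\phi_1$, where
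$$\phi_1^{-2}=\phi^{-2}+1 .$$
Distances in $X$ are at most those in $X_0$, with equality when one of the two points is fixed by the action. So $X_1$ and $X_2$ remain convex and at distance $\frac\pi2$. Their dimensions add up to $\dim X-2$.

\begin{lemma}
$X$ has curvature $\geq1$.
\end{lemma}

\noindent{\bf Proof.} Take a plane in $U$ with an $X_0$-orthonormal basis $v,w$ such that $w\perp e$, and put $\alpha=\langle v,e\rangle$. Lift all vectors horizontally to $Y$. Then $e=\sin t\,e_1-\cos t\,e_2$, where $e_i=\xi_i/|\xi_i|$. We can write
$$v=\alpha e+v_0\partial_t+v_1+v_2,\qquad w=w_0\partial_t+w_1+w_2,$$
with $v_i,w_i$ tangent to $\Sigma_i$ and orthogonal to $e_i$.

In $Y$ we have $k_{11}=1+3/\cos^2t$ and $k_{22}=1+3/\sin^2t$, and the other $k_{ij}$ equal $1$. Also $|\xi|=\frac12$, and the dual form of $\xi$ is $\xi^\flat=\frac14(\cos^2t\,\beta_1+\sin^2t\,\beta_2)$. By O'Neill's formula, $D=\sec_{X_0}(v,w)-1$ equals
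$$3\omega^2+\frac{3}{\cos^2t}\big(\alpha^2\sin^2t\,|w_1|^2+|v_1\wedge w_1|^2\big)+\frac3{\sin^2t}\big(\alpha^2\cos^2t\,|w_2|^2+|v_2\wedge w_2|^2\big),$$
where, with $J$ the complex structures,
$$\omega=d\xi^\flat(v,w)=\alpha w_0+2\langle Jv_1,w_1\rangle+2\langle Jv_2,w_2\rangle .$$
Since $|\langle Jv_i,w_i\rangle|\leq|v_i\wedge w_i|$, we get
$$\alpha^2w_0^2\leq3\omega^2+12|v_1\wedge w_1|^2+12|v_2\wedge w_2|^2\leq4D .$$
Now $\phi^2\leq\min(\frac1{16},\frac14\tan^2t,\frac14\cot^2t)$, and therefore
$$\phi^2\alpha^2=\phi^2\alpha^2\big(w_0^2+|w_1|^2+|w_2|^2\big)\leq\frac D4+\frac D{12}\leq D .$$

Every horizontal plane for $X_0\times\mathbb S^1\to X$ over $U$ has a basis $(v,\pm\phi\alpha)$, $(w,0)$ with $v,w$ as above. Its curvature in the product is $(1+D)/(1+\phi^2\alpha^2)\geq1$. By O'Neill's formula, $\sec_X\geq1$ on $U$.

It remains to globalize. Since $\phi_1/\phi\to1$ at $X_1\cup X_2$, the tangent cones of $X$ and $X_0$ agree there. Each has a cone over a sphere of radius $\frac12$ as a factor, so it is not Euclidean. In an Alexandrov space, the tangent cones at interior points of a minimal geodesic are all isometric ([P1]). Hence minimal geodesics between points of $U$ stay in $U$. Thus $U$ is a geodesic space that locally has curvature $\geq1$. By [P2], the completion of such a space has curvature $\geq1$, and the completion of $U$ is $X$. \hfill$\Box$

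\begin{lemma}
A compact convex set $C\supset X_1\cup X_2$ has the same dimension as $X$.
\end{lemma}

\noindent{\bf Proof.} The set $C\cap U$ is nonempty, closed in $U$ and locally convex. So it has a relatively open piece $C^\circ$ that is a smooth submanifold ([CG]). Let $z\in C^\circ$ lie over $(x_1,x_2)\in X_1\times X_2$, and let $H_i$ be the horizontal lift of $TX_i$.

Project $X$ to the spherical cone $dt^2+\cos^2t\,g_{X_1}$. This projection is $1$-Lipschitz. In $U$ it preserves length exactly on the curves tangent to $\mathbb R\partial_t\oplus H_1$. Hence, for $x_1'\in X_1$ near $x_1$, the minimal geodesic from $z$ to $x_1'$ is unique and is the lift of the minimal geodesic in the cone. These geodesics lie in $C$, and their initial directions span $\mathbb R\partial_t\oplus H_1$.

The same argument applies to $X_2$, so $T_zC^\circ\supset\ker\beta$ for all $z\in C^\circ$. But $d\beta$ is nowhere zero on $\ker\beta$, so $\ker\beta$ has no integral hypersurface. Hence $C^\circ$ is open in $U$. \hfill$\Box$

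\begin{lemma}
$X$ is not isometric to $(Y_1*Y_2)/G$ for any compact group $G$ acting isometrically on $Y_1$ and $Y_2$.
\end{lemma}

\noindent{\bf Proof.} In any spherical join,
\begin{equation}\label{dist}
\cos\big|(y_1,y_2,t)\,(y_1',y_2',t')\big|=\cos t\cos t'\cos|y_1y_1'|+\sin t\sin t'\cos|y_2y_2'| .
\end{equation}
In $Y$ both terms on the right are nonnegative. Using the circle action we can make either $|y_1y_1'|$ or $|y_2y_2'|$ at most $\frac\pi4$. So two points of $X_0$, and hence of $X$, are at distance less than $\frac\pi2$ unless one lies in $X_1$ and the other in $X_2$.

Suppose that $X=(Y_1*Y_2)/G$. After relabelling, $Y_i/G\subset X_i$. Pick $x_i\in Y_i/G$. The part of $U$ over $(x_1,x_2)$ is a surface of revolution
$$S=\{dt^2+\phi_1^2\,d\alpha^2\},$$
whose meridians $\gamma_\alpha$ are minimal geodesics from $x_1$ to $x_2$. It is totally geodesic, being a component of the fixed set of the isometry induced by the unitary reflections about the complex lines $x_1$ and $x_2$.

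Each $\gamma_\alpha$ lifts to a segment from $Y_1$ to $Y_2$ in the join. Fix $t\in(0,\frac\pi4)$, and put $t'=\frac\pi2-t$ and $\Delta=t'-t$. Then $\cos t\cos t'=\sin t\sin t'=\frac12\cos\Delta$. Maximizing (\ref{dist}) over $G$, we see that for each $\alpha$
\begin{equation}\label{inv}
\frac{\cos|\gamma_0(t)\gamma_\alpha(t')|}{\cos\Delta}\quad\text{is independent of }t .
\end{equation}

On the other hand, $\gamma_0|_{[t,t']}$ lies in the interior of a minimal geodesic. So for small $\alpha$ the distance in (\ref{inv}) is realized in $S$. Clairaut's relation gives
$$|\gamma_0(t)\gamma_\alpha(t')|=\Delta+\frac{\alpha^2}{2I}+O(\alpha^4),\qquad I=\int_t^{t'}\phi_1^{-2}=16\tan\Delta+\Delta .$$
The quotient in (\ref{inv}) therefore equals
$$1-\frac{\alpha^2}{2(16+\Delta\cot\Delta)}+O(\alpha^4).$$
This depends on $t$, a contradiction. \hfill$\Box$

\vskip2mm

The three lemmas prove Theorem 0.3.

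\vskip8mm

\noindent{\bf\Large Appendix}

\vskip4mm

\noindent{\bf A.1.} On the constant $c$ in part (a)

\vskip2mm

Let $\mathbb K\neq\mathbb O$. Choose the functions, the constants and $\varepsilon$ as in Part a for $\KP^5$. Use the same data in (\ref{h}) to define $g_\varepsilon=g+\varepsilon h$ on every $\KP^m$.

These tensors are invariant under the group of $\mathbb K$-unitary transformations of the last $m-1$ coordinates. They are also compatible with the standard inclusions $\KP^m\subset\KP^{m'}$. A point and three tangent vectors involve only four vectors of $\mathbb K^{m-1}$. So for $m\geq5$ the group moves them into $\KP^5$. In particular $g_\varepsilon$ is positive definite for all $m$.

The standard inclusions are totally geodesic for $g_\varepsilon$, since each is a component of the fixed set of a reflection. Hence (\ref{theta}) holds for all $m$.

For $m\leq5$, the distance $|pq|$ in $\KP^m$ is at least that in $\KP^5$. For $m\geq5$, an isometry fixing $p$ and $q$ moves any minimal geodesic between them into $\KP^5$, so the two distances agree. We may thus take for $c$ the least of the four excesses $|pq|-\frac\pi2$ obtained on $\mathbb{RP}^5$, $\mathbb{CP}^5$, $\mathbb{HP}^5$ and $\mathbb{OP}^2$. \hfill$\Box$

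\begin{thebibliography}{BGP}

\bibitem[An]{An} M. T. Anderson, {\it Metrics of positive Ricci curvature with large diameter}, Manuscripta Math. 68 (1990).

\bibitem[Be]{Be} A. L. Besse, {\it Manifolds All of Whose Geodesics Are Closed}, Springer, 1978.

\bibitem[BGP]{BGP} Yu. Burago, M. Gromov and G. Perelman, {\it A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).

\bibitem[Ch]{Ch} J. Cheeger, {\it Some examples of manifolds of nonnegative curvature}, J. Differential Geom. 8 (1973).

\bibitem[CG]{CG} J. Cheeger and D. Gromoll, {\it On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

\bibitem[GG]{GG} D. Gromoll and K. Grove, {\it A generalization of Berger's rigidity theorem for positively curved manifolds}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[GS]{GS} K. Grove and K. Shiohama, {\it A generalized sphere theorem}, Ann. of Math. 106 (1977).

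\bibitem[GW]{GW} L. Guijarro and F. Wilhelm, {\it Focal radius, rigidity, and lower curvature bounds}, arXiv:1603.04050.

\bibitem[ON]{ON} B. O'Neill, {\it The fundamental equations of a submersion}, Michigan Math. J. 13 (1966).

\bibitem[Ot]{Ot} Y. Otsu, {\it On manifolds of positive Ricci curvature with large diameter}, Math. Z. 206 (1991).

\bibitem[P1]{P1} A. Petrunin, {\it Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. 8 (1998).

\bibitem[P2]{P2} A. Petrunin, {\it A globalization theorem for non-complete Alexandrov spaces}, Ann. Global Anal. Geom. 49 (2016).

\bibitem[ReW]{ReW} P. Reiser and D. J. Wraith, {\it Intermediate Ricci curvatures and Gromov's Betti number bound}, arXiv:2208.13438.

\bibitem[ReZ]{ReZ} P. Reiser and M. Zarei, {\it Local topology of Riemannian manifolds with lower intermediate Ricci curvature bounds}, arXiv:2609.10268.

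\bibitem[RW]{RW} X. Rong and Y. Wang, {\it Finite quotient of join in Alexandrov geometry}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[St]{St} M. Strake, {\it Curvature increasing metric variations}, Math. Ann. 276 (1987).

\bibitem[SSW]{SSW} X. Su, H. Sun and Y. Wang, {\it An isometrical $\mathbb{CP}^n$-theorem}, arXiv:1506.03535.

\bibitem[Wi]{Wi} B. Wilking, {\it Index parity of closed geodesics and rigidity of Hopf fibrations}, Invent. Math. 144 (2001).

\bibitem[Wu]{Wu} H. Wu, {\it Manifolds of partially positive curvature}, Indiana Univ. Math. J. 36 (1987).

\end{thebibliography}

\end{document}
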